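\documentclass{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bd}{\mathbf d}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The Navier-Stokes Equations on a Freely Evolving Surface as the Limit of a Thin Liquid Film}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive Navier-Stokes equations on a surface of unknown, evolving shape from the three-dimensional free boundary Navier-Stokes equations. We consider a closed liquid film with thickness of order $\eps$. Its two free faces carry surface tension and, optionally, surfactant elasticity and bending stiffness. For stiff faces the limit is the inextensible surface Navier-Stokes system used in simulations of fluid deformable surfaces. For clean or moderately elastic faces it is the viscous sheet system with variable thickness. We prove that every smooth solution of the surface problem with bending stiffness, or under tension, is a limit of exact film solutions on its whole time interval. The errors in the two cases are of order $\eps^{1/2}$ and $\eps$ in every $C^r$ norm. The same bounds hold for all smooth film solutions with well-prepared initial data. No smallness or symmetry is assumed. The key step is a stability estimate that is uniform in $\eps$, although the Korn constant of the film is not.
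\end{abstract}

\section{Introduction}
Fluid membranes and liquid films are commonly modeled by Navier-Stokes equations on a surface that moves with the flow \cite{AD,JOR,KLG}. The numerical analysis of these equations has been developed in steps. Jankuhn and Reusken \cite{JR} analyzed trace finite element methods for the viscous term, the vector-Laplace operator $-\bP\Div_\Gamma E(\cdot)$. Later papers treat the surface Stokes equations \cite{JORZ}, surfaces with prescribed motion \cite{EM,ORS}, and energy stability for an unknown surface \cite{GN}. All this work takes the surface equations as given. It leaves open how far their solution is from a three-dimensional flow in a thin layer.

We summarize what is known about this model error. For a fluid between two \emph{fixed} walls the thin-film limit was justified by Temam and Ziane \cite{TZ} for the sphere and by Miura \cite{Mi20} for general closed surfaces. For moving surfaces the limit was computed formally in \cite{Mi18,NRV}; see \cite{BRS} for a comparison of derivations. Formal models for \emph{free} sheets and soap films are classical \cite{BNT,Ch,FHO,Ho}, and a related surface model with variable thickness is proposed in \cite{SV}. The rigorous free boundary limits in \cite{BN,GP} concern a layer on a solid substrate. We are not aware of a rigorous derivation of Navier-Stokes equations on a curved surface whose motion is itself unknown.

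\emph{The goal of this paper is to give such a derivation, with error bounds.} We start from a closed film of incompressible Newtonian liquid with two free faces and distinguish two regimes:
\begin{itemize}
\item The elastic modulus of the faces is large compared with their tension. The limit is the \emph{inextensible} surface Navier-Stokes system of \cite{JOR}, with or without bending forces. The error is $\mathcal O(\eps^{1/2})$.
\item The modulus is at most comparable to the tension. This includes the classical free boundary problem with constant surface tension. The limit is the \emph{extensible} viscous sheet system, and the error is $\mathcal O(\eps)$.
\end{itemize}
The main result is Theorem~\ref{main}. It applies to every smooth solution of the surface problem if the bending stiffness is positive, and to every smooth solution under tension otherwise. Existence of the three-dimensional flow on the whole time interval is part of the conclusion. The initial data of the film have to be well prepared.

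The main difficulty is already visible in \cite{JR}: the strain $E(\bv)$ controls the gradient of the tangential part of $\bv$ only. In a free film this corresponds to a Korn constant of order $\eps^{-1}$. If the linearized problem is estimated by viscous dissipation alone, the resulting growth rate is of order $\eps^{-2}$. We instead include the stress of the underlying flow in the energy. Together with the forces on the faces, it controls exactly the rotations that viscosity does not control.

Several tools are borrowed. Piecewise constant infinitesimal rotations in thin domains go back to \cite{KV}. Divergence-free Lie derivatives and a Nash-Moser iteration were used for the free boundary Euler equations in \cite{Li}. Starting Moser's iteration \cite{Mo} from a very accurate approximate solution, to compensate for negative powers of $\eps$, is the strategy of \cite{TeZ}.

Section~\ref{sectCont} introduces the film problem and the surface problem. In section~\ref{sectApprox} we construct approximate film solutions, and in section~\ref{sectLin} we formulate the linearized film problem. Section~\ref{sectAnalysis} contains the stability analysis and the error bounds.

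\section{Continuous problems}\label{sectCont}
Let $\Sigma$ be a smooth, closed, connected and oriented Riemannian surface, with gradient $\nabla_y$, divergence $\Div$ and Laplacian $\Delta$. For an embedding $x\colon\Sigma\to\R^3$ with image $\Gamma$ we identify functions on $\Gamma$ and on $\Sigma$. The area ratio $J$ and the unit normal $\bn$ are defined by $J\bn=\partial_1x\times\partial_2x$ in a positive orthonormal frame. Let $d_\Gamma\bv$ be the Jacobian of the constant normal extension of $\bv$. We set
\[
\bP=\mathbf I-\bn\bn^T,\quad \bH=d_\Gamma\bn,\quad \kappa=\tr\bH,\quad E(\bv)=\sym(\bP d_\Gamma\bv),\quad \bv=\bv_T+v_N\bn .
\]
The surface Korn inequality \cite{JOR}, \cite[Lemma 2.1]{JR} bounds $\|\bv_T\|_{H^1(\Gamma)}$ by a multiple of $\|E(\bv_T)\|_{L^2(\Gamma)}+\|\bv_T\|_{L^2(\Gamma)}$. Since $E(\bv)=E(\bv_T)+v_N\bH$, it implies
\begin{equation}\label{korn}
\|\bP d_\Gamma\bv\|_{L^2(\Gamma)}\le C\big(\|E(\bv)\|_{L^2(\Gamma)}+\|\bv\|_{L^2(\Gamma)}\big),\qquad \bv\in H^1(\Gamma)^3 .
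\end{equation}

The data are a viscosity $\nu>0$, a reference tension $\gamma$, a bending stiffness $\alpha\ge0$, a smooth gas pressure $\Pi(t)$ and a smooth body force $f\colon\R^3\times\R\to\R^3$. A surface with tension $\lambda$ is subject to the force
\[
G(x,\lambda):=J\big(\Div_\Gamma(\lambda\bP)+(\Pi+\alpha f_W)\bn\big),\qquad f_W:=\Delta_\Gamma\kappa+\kappa|\bH|^2-\tfrac12\kappa^3,
\]
per unit area of $\Sigma$. Here $f_W\bn$ is the negative first variation of $\frac12\int_\Gamma\kappa^2$.

\emph{Film problem.} Let $\Omega=\Sigma\times(-1,1)$, with points $(y,z)$ and faces $\Sigma_\pm=\Sigma\times\{\pm1\}$. Put $\nabla_\eps=(\nabla_y,\eps^{-1}\partial_z)$, and $\Div_\eps\zeta=\Div\zeta'+\eps^{-1}\partial_z\zeta_3$ for fields $\zeta=(\zeta',\zeta_3)$ with values in $T\Sigma\times\R$. The unknown $U=(X,p)$ consists of the particle position $X(y,z,t)\in\R^3$ and the pressure. With
\[
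F=\nabla_\eps X,\qquad L=F_tF^{-1},\qquad T=-p\mathbf I+2\nu\sym L,\qquad S=T\cof F,
\]
the problem reads
\begin{equation}\tag{F}\label{F}
\begin{aligned}
X_{tt}-\Div_\eps S-f(X,t)=0,\qquad \det F-1&=0&&\text{in }\Omega,\\
\pm\eps^{-1}Se_3-G(X_\pm,\lambda_\pm)&=0&&\text{on }\Sigma_\pm ,
\end{aligned}
\end{equation}
where $\lambda_\pm:=\gamma+k(J_\pm-1)$ and the index $\pm$ refers to the two faces. We write \eqref{F} as $\Phi(U)=0$.

This is the Lagrangian form of the incompressible Navier-Stokes equations in the film $X(\Omega,t)$. The velocity gradient is $L$ and the Cauchy stress is $T$. The faces move with the fluid and have tension $\eps\lambda_\pm$, elastic modulus $\eps k$ and bending stiffness $\eps\alpha$. The factor $\eps$ makes these forces comparable to the inertia of the film. For $k=\alpha=0$ we have the usual problem with constant surface tension. The two regimes are
\[
\text{(E)}\quad k\ge0\text{ fixed},\ \ \delta:=\eps;\qquad\qquad
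\text{(I)}\quad k=\eps^{-1/2},\ \ \delta:=\eps^{1/2}.
\]

\emph{Surface problem.} For embeddings $x(\cdot,t)$ and a scalar function $\lambda$ define
\[
\bv=x_t,\qquad g=1/J,\qquad T^0=2\nu\big(E(\bv)+(\Div_\Gamma\bv)\bP\big),\qquad \sigma=gT^0+\lambda\bP .
\]
The surface problem is
\begin{equation}\tag{S}\label{S}
\begin{gathered}
g\big(x_{tt}-f(x,t)\big)=\Div_\Gamma\sigma+(\Pi+\alpha f_W)\bn,\\
\lambda=\gamma+k(J-1)\ \text{ in regime (E)},\qquad J=1\ \text{ in regime (I)}.
\end{gathered}
\end{equation}
In regime (E) it describes a viscous sheet of thickness $2\eps g$. In regime (I), with $\pi=-\lambda$ and the material derivative $\dot\bv$, it is the system
\begin{equation}\label{SNS}
\dot\bv=-\nabla_\Gamma\pi+2\nu\Div_\Gamma E(\bv)+\pi\kappa\bn+(\Pi+\alpha f_W)\bn+f,\qquad \Div_\Gamma\bv=0
\end{equation}
of \cite{GN,JOR}, posed on a surface that moves with the velocity $\bv$.

\begin{assumption}\label{ass}
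The pair $(x,\lambda)$ is a $C^\infty$ solution of \eqref{S} on $\Sigma\times[0,t_*]$, and each $x(\cdot,t)$ is an embedding. If $\alpha=0$, then $\lambda>0$ and $\sigma$ is positive definite on every tangent plane.
\end{assumption}

We fix such a solution. Put $m=2$ if $\alpha>0$ and $m=1$ if $\alpha=0$. Choose a constant $\lambda_0\ge0$, with $\lambda_0=0$ if $\alpha=0$, such that $\lambda+\lambda_0>0$ and $\sigma+\lambda_0\bP$ is positive definite on the tangent planes.

\begin{remark}\rm
In regime (I) we have $\tr\sigma=2\lambda$, so the condition on $\sigma$ implies $\lambda>0$. An inflated sphere at rest is the simplest example. Every smooth area preserving motion of embedded surfaces is an example, for suitable $\lambda$ and $f$. For $\alpha>0$, local well-posedness of the inextensible model in Sobolev spaces is treated in \cite{ALP,WZZ}.
\end{remark}

Throughout, $\eps$ is sufficiently small and $|\cdot|_j$ is the $C^j$ norm in $(y,z,t)$. We write $a\lesssim b$ if $a\le Cb$, and $a\preceq b$ if $a\le\eps^{-N}b$. The numbers $C$ and $N$ may depend on the data, on $(x,\lambda)$ and on the order of the norms, but not on $\eps$. A function is $\mathcal O(\eps^\infty)$ if each of its $C^j$ norms is $\lesssim\eps^N$ for every $N$. It is \emph{flat} at $t_0$ if all its derivatives vanish for $t=t_0$.

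\section{Approximate film solutions}\label{sectApprox}
We first solve the linearized surface problem. As in \cite{ALP,WZZ}, it splits into a parabolic part and a wave or plate equation.

\begin{lemma}\label{lemsurf}
The linearization of \eqref{S} at $(x,\lambda)$ has a smooth solution $(\xi,\lambda')$ on $\Sigma\times[0,t_*]$ for arbitrary smooth right-hand sides in both equations.
\end{lemma}
\begin{proof}
Write $\xi=\nabla_yx\,Y+\beta\bn$. By $O_j$ we denote linear pseudodifferential operators on $\Sigma$ of order at most $j$ that depend smoothly on $t$. With the metric $a=\nabla_yx^T\nabla_yx$ we have
\[
J\Div_\Gamma\sigma=\Div(\nabla_yx\,Z),\qquad Z^{ij}=\nu(a^{ip}a^{jq}+a^{ij}a^{pq})\partial_ta_{pq}+\lambda Ja^{ij}.
\]
The variation of $a$ is $2E(Y)+2\beta\bH$, which contains no derivative of $\beta$. If $Z'$ is the variation of $Z$, the normal component of $\Div(\nabla_yx\,Z')$ is $-\bH:Z'$. The variation of $f_W$ is
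\begin{equation}\label{varW}
-\Delta_\Gamma^2\beta+O_2(\beta)+O_0(Y).
\end{equation}
Hence, up to smooth given terms, the linearized momentum equation has the form
\begin{equation}\label{split}
\begin{aligned}
gY_{tt}+\mathcal AY_t&=O_1(Y_t,\beta_t)+O_2(Y)+O_{m+1}(\beta)+\nabla_\Gamma\lambda',\\
g\beta_{tt}+\mathcal B\beta&=O_1(Y_t,Y)+O_0(\beta_t)+O_m(\beta)-\kappa\lambda'.
\end{aligned}
\end{equation}
At this stage the term $O_{m+1}(\beta)$ is only of order one. The operator $\mathcal AY=-2\nu g\bP\Div_\Gamma(E(Y)+(\Div_\Gamma Y)\bP)$ is strongly elliptic. Further, $\mathcal B=\alpha\Delta_\Gamma^2$ if $m=2$, and $\mathcal B=-\Div_\Gamma(\sigma\nabla_\Gamma\,\cdot)$ if $m=1$.

We eliminate $\lambda'$. In regime (E) it equals $kJ(\Div_\Gamma Y+\kappa\beta)$ plus a given function, so it fits into the other terms of \eqref{split}.

In regime (I) we have $g=1$, and $e:=\Div Y+\kappa\beta$ is prescribed. The operator $\Delta_\Gamma-\kappa^2$ is invertible, since $\kappa\not\equiv0$. By subtracting a field $\nabla_\Gamma\psi-\kappa\psi\bn$ from $\xi$ we reduce to the constraint $e=0$. We take zero initial data. The constraint is then equivalent to $e_{tt}=4\nu\Delta_\Gamma e_t$. We insert \eqref{split} in this equation. The third derivatives of $Y_t$ cancel, and it becomes
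\[
(\Delta_\Gamma-\kappa^2)\lambda'=O_2(Y_t,\beta_t)+O_3(Y)+O_{2m}(\beta)
\]
up to given terms. Since $2m-2\le m$, this $\lambda'$ also fits into the other terms of \eqref{split}.

It remains to solve \eqref{split} without $\lambda'$. Let $s$ be a positive multiple of $4$, and call the right-hand sides $R_1,R_2$. The operator $g^{-1}\mathcal B$ is elliptic, self-adjoint and nonnegative on $L^2(\Sigma)$. The decoupled equations therefore have the standard bounds
\[
\|Y_t\|_{L^\infty H^s\cap L^2H^{s+1}}\lesssim\|R_1\|_{L^2H^{s-1}},\qquad
\|\beta_t\|_{L^\infty H^s}+\|\beta\|_{L^\infty H^{s+m}}\lesssim\|R_2\|_{L^1H^s}
\]
for zero initial data. On an interval of length $l$, the coupling terms in $R_1,R_2$ are bounded by $C\sqrt l$ times the sum of the left-hand sides. A contraction argument on consecutive short intervals gives a unique solution on $[0,t_*]$. As $s$ is arbitrary, this solution is smooth.
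\end{proof}

We extend $(x,\lambda)$ smoothly to small negative times and put $F^0=(\nabla_yx,\,g\bn)$.

\begin{lemma}\label{lemapprox}
There are smooth functions $U^a=(X^a,p^a)$ on $\overline\Omega\times[-\eps,t_*]$ with $\Phi(U^a)=\mathcal O(\eps^\infty)$. For $U=U^a$ and every $j$ we have
\begin{equation}\label{close}
|X-x|_j+|F-F^0|_j+|T-T^0|_j+|\lambda_\pm-\lambda|_j\lesssim\delta,\qquad|\partial_zF|_j\lesssim\eps .
\end{equation}
\end{lemma}
\begin{proof}
Write $X=\bar x(y,t)+\eps\int_0^z\bd$, so that $F=(\nabla_yX,\bd)$. We regard $(\bar x,\bd,p,\lambda_+,\lambda_-)$ as the unknowns. Let $S=(S',Se_3)$, $Q=X_{tt}-\Div S'-f$ and $G_\pm=G(X_\pm,\lambda_\pm)$. Integration in $z$ shows that \eqref{F} is equivalent to
\begin{equation}\label{regular}
\det F=1,\qquad Se_3=-\eps G_-+\eps\int_{-1}^zQ,\qquad \int_{-1}^1Q=G_++G_-,
\end{equation}
together with the law for $\lambda_\pm$. In regime (I) we write this law as
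\[
J_++J_--2=\delta(\lambda_++\lambda_--2\gamma),\qquad \lambda_+-\lambda_-=\delta\,\frac{J_+-J_-}{\eps}.
\]
The last quotient is a smooth expression in the unknowns and $\eps$. Thus all equations depend smoothly on $\delta$, up to $\delta=0$.

Let $\delta=0$. For any motion $x$ take $\bd=g\bn$ and $p=-2\nu\Div_\Gamma\bv$. Then $\det F=1$, $L\bP=d_\Gamma\bv$ and $L\bn=-(d_\Gamma\bv)^T\bn-(\Div_\Gamma\bv)\bn$. This gives $T=T^0$. So the first two equations in \eqref{regular} hold for every motion, and the remaining equations reduce to \eqref{S} with $\lambda_\pm=\lambda$.

We show that the linearization at this solution, for $\delta=0$, is surjective on smooth functions. First vary only $(\bd,p)$, by $(\bd',p')$. The first two equations have the linearizations
\[
J\bn\cdot\bd'\qquad\text{and}\qquad -Jp'\bn+\nu J^2(\mathbf I+\bn\bn^T)(\bd'_t-L\bd').
\]
The first determines $\bn\cdot\bd'$. The tangential part of the second is a linear ordinary differential equation for $\bP\bd'$, which we solve with zero initial value. Its normal part determines $p'$. Next add a variation of $(\bar x,\lambda_\pm)$, with $(\bd,p)$ following the formulas of the previous paragraph. This does not affect the first two equations. The remaining ones determine $\lambda'_+-\lambda'_-$ and leave the problem of Lemma~\ref{lemsurf} for $\xi$ and $\frac12(\lambda'_++\lambda'_-)$.

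We can therefore determine a formal power series solution in $\delta$, order by order. The leading coefficient of $\bd$ does not depend on $z$. In regime (I) the same holds for the coefficient of $\delta$, because $\delta$ enters the first two equations only through $\eps=\delta^2$. Hence $\partial_z\bd=\mathcal O(\eps)$.

We extend the coefficients smoothly to $t<0$, preserving independence of $z$, and sum the series by Borel's lemma. The residuals are smooth in $(\delta,y,z,t)$ and vanish to infinite order on $\{\delta=0,\ t\ge0\}$. So they are $\mathcal O(\eps^\infty)$ for $t\ge-\eps$. This proves both assertions.
\end{proof}

\section{Linearized film problem}\label{sectLin}
We linearize at a smooth state $U=U^a+u$ on an interval $I=[t_0,t_1]\subset[-\eps,t_*]$. The state need not solve \eqref{F}. We fix a sufficiently large integer $d$ and assume $|u|_d\le\eps^2$. Then \eqref{close} holds for $j\le d-2$. All constants below are uniform in $u$ and $I$.

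Let $(\xi,q)$ be a variation of $U$ and $\varphi$ a test function. Put $\jmath=\det F$, $\nabla\xi=\nabla_\eps\xi\,F^{-1}$ and $D\xi=\sym\nabla\xi$. We use the Piola transformation
\[
\xi=M\zeta,\qquad\varphi=M\eta,\qquad M=F/\jmath .
\]
The variation of $\det F$ is $\jmath\tr\nabla\xi=\Div_\eps\zeta$. Thus the constraint on $\zeta$ is independent of $t$ and $U$. On the faces, $\xi_N:=\xi\cdot\bn_\pm=\zeta_3/J_\pm$. By \eqref{close}, $\nabla_\eps M$ and $\nabla_\eps M_t$ are bounded.

For $\Div_\eps\zeta=0$, the variation of $S:\nabla_\eps\varphi=\jmath\,T:\nabla\varphi$ is
\[
-q\Div_\eps\eta+2\nu\jmath\,(\nabla\xi_t-L\nabla\xi):D\varphi-\jmath\,T:(\nabla\varphi\nabla\xi).
\]
In the last term we substitute $\nabla\varphi=2D\varphi-\nabla\varphi^T$.

On a face, omitting the index $\pm$, the variation of $J$ is
\begin{equation}\label{defB}
B\zeta:=J\Div_\Gamma\xi=\Div(J\jmath^{-1}\zeta')+J\Div_\Gamma(\jmath^{-1}\zeta_3Fe_3).
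\end{equation}
The tension contributes $\int_\Sigma\lambda B\eta$ to $-\int_\Sigma G\cdot\varphi$. The second variation of $J$ is
\[
J(\nabla_\Gamma\xi_N-\bH\xi)\cdot(\nabla_\Gamma\varphi_N-\bH\varphi)+\bn\cdot(\partial_1\xi\times\partial_2\varphi+\partial_1\varphi\times\partial_2\xi).
\]
If the last term is multiplied by $\lambda$ and integrated by parts, the second derivatives of $\xi$ cancel. Using also \eqref{varW}, the variation of $-\int_\Sigma G\cdot\varphi$ becomes
\[
k\int_\Sigma B\zeta\,B\eta+w(\zeta_3,\eta_3)+\int_\Sigma(Q_1\zeta+\tilde Q_m\zeta_3)\cdot\eta ,
\]
where
\[
w(\zeta_3,\eta_3):=\int_\Sigma J\big(\alpha\,\Delta_\Gamma\xi_N\,\Delta_\Gamma\varphi_N+(\lambda+\lambda_0)\nabla_\Gamma\xi_N\cdot\nabla_\Gamma\varphi_N\big).
\]
Here $Q_1$ and $\tilde Q_m$ are differential operators on $\Sigma$ of order $1$ and $m$, with coefficients bounded in $C^1$. The term with $\lambda_0$ is compensated in $\tilde Q_m$.

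With a constant $K$ that is chosen below, we define the symmetric forms
\begin{align*}
a_2(\zeta,\eta)&:=\int_\Omega\xi\cdot\varphi,\qquad\quad
a_1(\zeta,\eta):=\int_\Omega2\nu\jmath\,D\xi:D\varphi+a_2(\zeta,\eta),\\
a_0(\zeta,\eta)&:=\int_\Omega\jmath\,T:(\nabla\varphi^T\nabla\xi)+\sum_\pm\Big(k\int_{\Sigma_\pm}B\zeta\,B\eta+w_\pm(\zeta_3,\eta_3)\Big)+Ka_1(\zeta,\eta).
\end{align*}
Let $\|\cdot\|$ be the norm of $L^2(\Omega)$ and $\|\cdot\|_{s,\pm}$ that of $H^s(\Sigma_\pm)$. We put
\begin{gather*}
\|\zeta\|_1^2:=\|\zeta\|^2+\|\nabla_\eps\zeta\|^2,\qquad\|\zeta\|_D^2:=a_1(\zeta,\zeta),\\
\|\zeta\|_V^2:=\|\zeta\|_1^2+\sum_\pm\big(\|\zeta_3\|_{m,\pm}^2+k\|B\zeta\|_{0,\pm}^2\big).
\end{gather*}
Terms with a factor $k$ are omitted if $k=0$. Let $V$ be the space of fields with $\|\zeta\|_V<\infty$ and $\Div_\eps\zeta=0$. By \eqref{defB} it does not depend on $t$. The linearized problem is to find $\zeta\colon I\to V$ such that
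\begin{equation}\tag{L}\label{L}
\cL(\zeta,\eta):=a_2(\zeta_{tt},\eta)+a_1(\zeta_t,\eta)+a_0(\zeta,\eta)+R(\zeta,\eta)=\ell(\eta)\quad\text{for all }\eta\in V.
\end{equation}
The form $R$ collects the remaining terms. With uniformly bounded coefficients $A_i$,
\[
R(\zeta,\eta)=\int_\Omega(A_1\zeta_t+A_2\zeta)\cdot\varphi+(A_3\nabla_\eps\zeta+A_4\zeta):D\varphi+\sum_\pm\int_{\Sigma_\pm}(Q_1\zeta+\tilde Q_m\zeta_3)\cdot\eta .
\]
We write $\|\ell\|_*:=\sup_{\eta\in V}\ell(\eta)/\|\eta\|_1$ and $\|\ell\|_\cY^2:=\int_I\|\ell\|_*^2\,dt$.

\section{Error analysis}\label{sectAnalysis}
Negative powers of $\eps$ are harmless as factors, because $\Phi(U^a)=\mathcal O(\eps^\infty)$. They must not enter the exponent in Gronwall's lemma. We first derive an energy estimate with this property. We then bound higher derivatives and solve the nonlinear problem.

\subsection{Korn type inequalities}
\begin{lemma}\label{lemkorn}
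There are $c,K_0>0$, independent of $\eps$ and $K$, such that
\begin{align}
\eps\|\zeta\|_1+\|\zeta\|_{0,\pm}&\lesssim\|\zeta\|_D,\label{K1}\\
a_0(\zeta,\zeta)&\ge c\|\zeta\|_V^2+(K-K_0)\|\zeta\|_D^2 .\label{K2}
\end{align}
For fixed $K$ we also have
\begin{equation}\label{K3}
|R(\zeta,\eta)|\lesssim(\|\zeta_t\|+\|\zeta\|_V)\|\eta\|_D .
\end{equation}
\end{lemma}
\begin{proof}
Divide $\Sigma$ into shape regular curved triangles $\omega$ of size $\eps$, and let $Q=\omega\times(-1,1)$. The sets $\eps^{-1}X(Q)$ are uniformly bi-Lipschitz images of a fixed prism. So Korn's inequality holds on them with a uniform constant. Hence $\xi=b+WX+\rho$ on $Q$, with a constant vector $b$, a constant skew-symmetric matrix $W$ and
\begin{equation}\label{local}
\|\nabla\rho\|_Q+\eps^{-1}\|\rho\|_Q+\eps^{-1}\|\rho\|_{\omega\times\{\pm1\}}\lesssim\|D\xi\|_Q .
\end{equation}
These are $L^2$ norms over the indicated sets. For the last term we used $\|\rho\|_{\omega\times\{\pm1\}}\lesssim\|\rho\|_Q+\eps\|\nabla\rho\|_Q$. Since $\eps\|W\|_Q\lesssim\|b+WX\|_Q$, we obtain \eqref{K1}, also on each $Q$ separately.

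We regard $W$ as a piecewise constant function. With $\bP$ and $\bn$ of the limit surface, it is determined by the in-plane rotation $\bP W\bP$ and the tilt $\tau:=W^T\bn$. Let $\bar\xi$ be the mean of $\xi$ over $z$. By \eqref{close} and \eqref{local},
\[
\|d_\Gamma\bar\xi-W\bP\|\lesssim\|D\xi\|+\delta\|\nabla\xi\|.
\]
The same bound holds for $E(\bar\xi)$, because $\bP W\bP$ is skew-symmetric. Now \eqref{korn} yields
\begin{equation}\label{inplane}
\|\bP W\bP\|\lesssim\|\zeta\|_D+\delta\|\nabla\xi\|,\qquad\text{and hence}\qquad\|\zeta\|_1\lesssim\|\tau\|+\|\zeta\|_D .
\end{equation}

We next compare $\tau$ with the slope of the faces. On $\omega\times\{\pm1\}$,
\[
\nabla_{\Gamma_\pm}\xi_N=W^T\bn_\pm+(d_{\Gamma_\pm}\rho)^T\bn_\pm+\bH_\pm\xi .
\]
Let $\varrho>0$. Take $\vartheta\in C_c^\infty(\omega)$ with $0\le\vartheta\le1$, mean value at least $1-\varrho$, and $|\nabla_y\vartheta|\le C_\varrho/\eps$. Multiply the identity by $\vartheta$, integrate over $\omega$, and integrate the term with $\rho$ by parts. With \eqref{local} we get
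\[
(1-\varrho)\|\tau\|_\omega\le\|\nabla_{\Gamma_\pm}\xi_N\|_\omega+C_\varrho(\|D\xi\|_Q+\|\xi\|_Q)+C\delta\|W\|_Q .
\]
The positive weight $J_\pm(\lambda_\pm+\lambda_0)$ is constant on $\omega$ up to $\mathcal O(\delta)$. Squaring and summing, we find for $\delta\le\varrho$
\[
w_\pm(\zeta_3,\zeta_3)\ge\int_\Sigma J(\lambda+\lambda_0)|\tau|^2-C\varrho\|\zeta\|_1^2-C_\varrho\|\zeta\|_D^2 .
\]
Since $T^0=\bP T^0\bP$, we have $T^0:(W^TW)=\tau\cdot T^0\tau+\mathcal O(|\bP W\bP|^2)$. Thus \eqref{close}, \eqref{local} and \eqref{inplane} give
\[
\int_\Omega\jmath\,T:(\nabla\xi^T\nabla\xi)\ge2\int_\Sigma\tau\cdot T^0\tau-C\varrho\|\zeta\|_1^2-C_\varrho\|\zeta\|_D^2 .
\]
The leading terms of these three lower bounds add up to
\[
2\int_\Sigma J\,\tau\cdot(\sigma+\lambda_0\bP)\tau\gtrsim\|\tau\|^2 .
\]
For small fixed $\varrho$, \eqref{inplane} now gives \eqref{K2} with $\|\zeta\|_1$ in place of $\|\zeta\|_V$. The face terms in $a_0$ are nonnegative and bounded by $a_0(\zeta,\zeta)-K\|\zeta\|_D^2+C\|\zeta\|_1^2$. As $w_\pm$ is elliptic of order $2m$, \eqref{K2} follows.

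For \eqref{K3}, all terms are covered by \eqref{K1}, except those of the form $\int_{\Sigma_\pm}A\nabla_y\zeta\cdot\eta$. We extend $A$ constantly in $z$ and write such a term as
\[
\int_\Omega\partial_z\Big(\frac{z\pm1}2A\nabla_y\zeta\cdot\eta\Big).
\]
In the part that contains $\nabla_y\partial_z\zeta$ we integrate by parts in $y$. Since $\|\partial_z\cdot\|\le\eps\|\cdot\|_1$, the result is $\lesssim\|\zeta\|_1(\|\eta\|+\eps\|\eta\|_1)$. Now apply \eqref{K1}.
\end{proof}

\subsection{Uniform stability}
\begin{lemma}\label{lemenergy}
Let $\zeta\in C^\infty(I;V)$ be flat at $t_0$ and solve \eqref{L}. Then
\begin{equation}\label{energy}
\sup_I\big(\|\zeta_t\|^2+\|\zeta\|_V^2\big)+\int_I\|\zeta_t\|_D^2\,dt\lesssim\eps^{-2}\|\ell\|_\cY^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal E=a_2(\zeta_t,\zeta_t)+a_0(\zeta,\zeta)$, with $K\ge K_0$. We test with $\eta=\zeta_t+\chi$, where $\chi\in V$ satisfies
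\begin{equation}\label{chi}
\begin{gathered}
\|\chi\|\lesssim\|\zeta\|_D,\qquad\|\chi_t\|\lesssim\|\zeta\|_D+\|\zeta_t\|_D,\\
\|\chi\|_1+\|\chi_3\|_{m,\pm}+\sqrt k\,\|B\chi-B_t\zeta\|_{0,\pm}\lesssim\|\zeta\|_V .
\end{gathered}
\end{equation}
Here $B_t$ is obtained by differentiating the coefficients of $B$. If $k>0$, then \eqref{defB} gives $\|\Div\zeta'\|_{0,\pm}\lesssim\|\zeta\|_V$. So in regime (E) we can take $\chi=0$.

In regime (I) the factor $k$ is unbounded and a correction is needed. By \eqref{close}, the coefficients of $B$ and their time derivatives differ by $\mathcal O(\delta)$ from those of $B^0\zeta=\Div\zeta'+\kappa\zeta_3$. Let $\zeta_3^\pm$ be the traces of $\zeta_3$, and define
\[
(\Delta-\kappa^2)\psi=\kappa_t\zeta_3^+,\qquad\chi=(\nabla_y\psi,\ -\kappa\psi-\eps z\Delta\psi).
\]
Then $\Div_\eps\chi=0$. Elliptic regularity and \eqref{K1} give all bounds in \eqref{chi} except the last. On $\Sigma_\pm$ we have
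\[
B^0\chi-B^0_t\zeta=\kappa_t(\zeta_3^+-\zeta_3^\pm)\mp\eps\kappa\Delta\psi ,
\]
and $\|\zeta_3^+-\zeta_3^-\|_{L^2(\Sigma)}\lesssim\eps\|\zeta\|_1$. Hence $\|B\chi-B_t\zeta\|_{0,\pm}\lesssim\delta\|\zeta\|_V$. Since $k=1/\delta$, this proves \eqref{chi}.

In both regimes it follows that
\[
a_0(\zeta,\zeta_t+\chi)-\frac12\frac d{dt}a_0(\zeta,\zeta)=\sum_\pm k\int_{\Sigma_\pm}B\zeta\,(B\chi-B_t\zeta)+\mathcal O(\mathcal E)=\mathcal O(\mathcal E).
\]
In $a_2(\zeta_{tt},\chi)$ we move one time derivative to the other factors. With \eqref{K1}, \eqref{K3}, \eqref{chi} and Young's inequality we arrive at
\[
\frac d{dt}\Big(\frac12\mathcal E+a_2(\zeta_t,\chi)\Big)+\frac12\|\zeta_t\|_D^2\lesssim\mathcal E+\eps^{-2}\|\ell\|_*^2 .
\]
The constants in \eqref{chi} do not depend on $K$. By \eqref{K2} we can therefore fix $K$ such that $|a_2(\zeta_t,\chi)|\le\frac14\mathcal E$. Gronwall's lemma completes the proof.
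\end{proof}

\subsection{Bounds for higher derivatives}
We introduce a norm in which each term of $\cL$ is bounded separately:
\[
\|\zeta\|_\cX^2:=\int_I\Big(\|\zeta_{tt}\|^2+\|\zeta_t\|_1^2+\|\zeta\|_1^2+\sum_\pm\big(\|\zeta_3\|_{2m-\frac12,\pm}^2+k\|\Div\zeta'\|_{\frac12,\pm}^2\big)\Big)dt .
\]
By the trace theorem and \eqref{defB},
\begin{equation}\label{bounded}
\|\cL(\zeta,\cdot)\|_\cY\preceq\|\zeta\|_\cX .
\end{equation}
This bound does not use $\Div_\eps\eta=0$. It also holds if the coefficients of $\cL$ are differentiated once with respect to $t$ or $y$.

\begin{lemma}\label{lemgain}
Let $\zeta$ be as in Lemma~\ref{lemenergy}, with $\ell,\ell_t\in\cY$. There is $N_0$ such that, uniformly for $0<h\le\eps^{N_0}$,
\begin{equation}\label{gain}
\|\zeta\|_\cX\preceq h\|\ell_t\|_\cY+h^{-3}\|\ell\|_\cY .
\end{equation}
\end{lemma}
\begin{proof}
Fix $t$ and put $n_0=\|\zeta_t\|_1+\|\zeta\|_V+\|\ell\|_*$ and $n_1=n_0+\|\zeta_{tt}\|$. Prescribe smooth values of $\eta$ on one face, with $\int_\Sigma\eta_3=0$, and zero values on the other. The divergence equation on the fixed domain $\Omega$, applied to $(\eta',\eta_3/\eps)$, gives an extension $\eta\in V$ with $\|\eta\|_1\preceq\|\eta\|_{\frac12,\pm}$. So \eqref{L} implies
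\[
\Big|k\int_{\Sigma_\pm}B\zeta\,B\eta+w_\pm(\zeta_3,\eta_3)\Big|\preceq n_1\|\eta\|_{\frac12,\pm}.
\]
For boundary values $(0,1)$ this bound is immediate, so the mean value condition can be dropped. Taking $\eta_3=0$ bounds $\nabla_y(kJ_\pm\jmath^{-1}B\zeta)$ in $H^{-1/2}$. Hence $k\|B\zeta\|_{\frac12,\pm}\preceq n_1$. Taking then $\eta'=0$ and using elliptic regularity for $w_\pm$ gives $\|\zeta_3\|_{2m-\frac12,\pm}\preceq n_1$. Finally, \eqref{defB} yields $\sqrt k\|\Div\zeta'\|_{\frac12,\pm}\preceq n_1$.

To bound $\zeta_{tt}$, let $\eta$ be its image under the Hodge heat semigroup of $\Sigma$ at time $h^2$. This semigroup commutes with $\Div_\eps$. Thus $\eta\in V$, with $\|\eta-\zeta_{tt}\|\lesssim h\|\zeta_{tt}\|_1$ and $\|\eta\|_V\preceq h^{-2}\|\zeta_{tt}\|_1$. By \eqref{L}, $|a_2(\zeta_{tt},\eta)|\preceq n_0\|\eta\|_V$. It follows that $\|\zeta_{tt}\|\preceq h\|\zeta_{tt}\|_1+h^{-3}n_0$. With \eqref{K1} and \eqref{energy} we obtain
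\[
\|\zeta\|_\cX\preceq h\Big(\int_I\|\zeta_{tt}\|_1^2\,dt\Big)^{1/2}+h^{-3}\|\ell\|_\cY<\infty .
\]
Now differentiate \eqref{L} in time and apply \eqref{energy} to $\zeta_t$. By \eqref{bounded}, the square root is $\preceq\|\ell_t\|_\cY+\|\zeta\|_\cX$. For $h\le\eps^{N_0}$ the last term is absorbed.
\end{proof}

In the next lemma, $\theta$ measures the cost of one derivative.

\begin{lemma}\label{lemtame}
Let $s\ge0$ be an integer and $\theta\ge1$. Assume
\begin{equation}\label{state}
|u|_j\le\eps^2\max(1,\theta^{j-d}),\qquad j\le s+2d .
\end{equation}
Let $\Xi$ be smooth and flat at $t_0$, with $|\Xi|_j\le A\theta^j$ for $j\le s+d$. Then $\Phi'(U)v=\Xi$ has a unique smooth solution $v=(\xi,q)$ that is flat at $t_0$. Uniformly in $\theta$,
\[
|v|_j\preceq A\theta^{j+d},\qquad j\le s .
\]
\end{lemma}
\begin{proof}
Let $\Xi_0$ be the right-hand side of the constraint. We subtract $(0,\eps\int_0^z\Xi_0)$ from $\zeta$. This leaves \eqref{L}, with $\ell$ given by smooth flat densities on $\Omega$ and $\Sigma_\pm$. Their $C^j$ norms are $\preceq A\theta^{j+4}$.

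\emph{Existence.} For fixed $\eps$, \eqref{L} is a damped second order equation on the fixed space $V$, with symmetric coercive $a_0$. We use Galerkin's method. Differentiate the Galerkin equations $j$ times and test with $\partial_t^{j+1}\zeta$. The terms with time derivatives of $a_0$ are integrated by parts in $t$. Lemma~\ref{lemkorn} and Gronwall's lemma then give bounds for every $j$, with constants that may depend on $\eps$. Hence there is a flat solution $\zeta\in C^\infty(I;V)$. It is unique by Lemma~\ref{lemenergy}. By \eqref{bounded}, the first part of the proof of Lemma~\ref{lemgain} and induction, all its time derivatives belong to $\cX$.

\emph{Derivatives in $t$ and $y$.} Choose finitely many divergence-free vector fields on $\Sigma$ that span every tangent plane. Their flows preserve $V$ and commute with $\Div$. A difference quotient of $\zeta$ along such a flow solves \eqref{L}. By \eqref{bounded}, its right-hand side is bounded in $\cY$, together with all time derivatives. Lemma~\ref{lemgain} and induction show that $\partial^\mu\zeta\in\cX$ for every product $\partial^\mu$ of time derivatives and Lie derivatives along these fields.

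Let $X_n=\max_{|\mu|=n}\|\partial^\mu\zeta\|_\cX$. By \eqref{state} and the chain rule, the form obtained by differentiating the coefficients of $\cL$ a total of $i\ge1$ times satisfies \eqref{bounded} with an extra factor $\theta^{i-1}$. We apply \eqref{gain} to $\partial^\mu\zeta$. The Leibniz rule gives
\[
X_n\preceq hX_n+h^{-3}\Big(A\theta^{n+5}+\sum_{i=1}^n\theta^iX_{n-i}\Big).
\]
We take for $h$ a large power of $\eps$ and absorb the first term. By induction, $X_n\preceq A\theta^{n+5}$ for $n\le s+4$.

\emph{Pressure.} The operator $\Div_\eps$ has a right inverse on $L^2(\Omega)$ with values in $H_0^1\oplus\operatorname{span}\{(0,z)\}$ and norm $\preceq1$. So there is a unique $q$ with $\cL(\zeta,\eta)-\ell(\eta)=\int_\Omega q\Div_\eps\eta$ for all $\eta$ with $\|\eta\|_V<\infty$. Differentiating this identity gives $\|\partial^\mu q\|_{L^2(\Omega\times I)}\preceq A\theta^{|\mu|+5}$.

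\emph{Derivatives in $z$.} We claim that
\begin{equation}\label{all}
\|\partial^\mu\zeta_t\|_{L^2(\Omega\times I)}\preceq A\theta^{|\mu|+5},\qquad\|\partial^{\mu'}q\|_{L^2(\Omega\times I)}\preceq A\theta^{|\mu'|+6}
\end{equation}
for all derivatives in $(y,z,t)$ with $|\mu|\le s+4$ and $|\mu'|\le s+3$. Suppose this holds if $\mu$ contains at most $l+1$ and $\mu'$ at most $l$ derivatives in $z$. The case $l=0$ has just been shown.

The constraint $\partial_z\zeta_3=-\eps\Div\zeta'$ gives one more $z$-derivative of $\zeta_3$. The first two components of the interior equation have the form
\[
C_1\partial_t\partial_z^2\zeta'+C_0\partial_z^2\zeta'=\mathcal R .
\]
Here $\mathcal R$ contains the data, $\zeta_{tt}$, $\nabla_yq$, and the spatial derivatives of $\zeta$ and $\zeta_t$ of order at most two that do not occur on the left. The matrices $C_0,C_1$ are bounded uniformly in $\eps$. For $b\in T\Sigma\times\{0\}$,
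\[
b\cdot C_1b=2\nu\jmath\,|\sym(Mb\otimes F^{-T}e_3)|^2\gtrsim|b|^2 .
\]
This is an ordinary differential equation in $t$ with a growth rate independent of $\eps$. Differentiating it, and using induction on $|\mu|$, gives one more $z$-derivative of $\zeta'$. The third component of the interior equation then expresses $\partial_zq$ through known terms. This proves \eqref{all}.

The same argument shows smoothness of all orders, so the boundary conditions hold classically. The asserted bound follows from \eqref{all} and Sobolev's embedding. We extend by zero to $t<t_0$, so that the embedding constant does not depend on $I$.
\end{proof}

\subsection{Solution of the nonlinear problem}
\begin{lemma}\label{lemNM}
For every $r$ there is $N$ such that the following holds for small $\eps$. Let $t_0\in\{-\eps,0\}$, and let $U^0$ and $\Xi$ be smooth on $[t_0,t_*]$. Assume that $|U^0-U^a|_N+|\Xi|_N\le\eps^N$ and that $\Phi(U^0)-\Xi$ is flat at $t_0$. Then there is a smooth $U$ such that $\Phi(U)=\Xi$, $U-U^0$ is flat at $t_0$, and $|U-U^a|_r\le\eps^r$.
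\end{lemma}
\begin{proof}
Lemma~\ref{lemtame} remains true if $d$ is increased, so we assume $d\ge r$. We use the usual smoothing operators, with
\[
|\cS_\theta v|_j\lesssim\theta^j|v|_0,\qquad|v-\cS_\theta v|_j\lesssim\theta^{j-s}|v|_s\quad(j\le s).
\]
We take a one-sided kernel in time, so that they preserve flatness at $t_0$. Put $a=12d+6$, $s=6a+8$, $\theta_0=\eps^{-N_1}$ and $\theta_{n+1}=\theta_n^{3/2}$. Starting from $U_0=U^0$, define
\[
\Psi_n=\Phi(U_n)-\Xi,\qquad\Phi'(U_n)v_n=-\cS_{\theta_n^{5/4}}\Psi_n,\qquad U_{n+1}=U_n+\cS_{\theta_{n+1}}v_n .
\]
With $e_n=|\Psi_n|_0$ we show by induction that
\begin{equation}\label{induct}
e_n\le\theta_n^{-a},\qquad|U_i-U_{i-1}|_j\le\theta_i^{j-d-1}\quad(1\le i\le n,\ j\le s+2d).
\end{equation}

For large $N_1$ and $N$, these bounds imply \eqref{state} for $U_n-U^a$ and $\theta=\theta_n$. Hence $|\Psi_n|_s\preceq\theta_n^s$. Lemma~\ref{lemtame}, with $\theta=\theta_n^{5/4}$, gives $|v_n|_j\preceq\theta_n^{5(j+d)/4}e_n$ for $j\le s$. Therefore
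\begin{equation}\label{step}
|U_{n+1}-U_n|_j\preceq\theta_{n+1}^{j+d}e_n\qquad\text{for every }j .
\end{equation}
By Taylor's formula, $\Psi_{n+1}$ is the sum of $(1-\cS_{\theta_n^{5/4}})\Psi_n$, of $\Phi'(U_n)(\cS_{\theta_{n+1}}-1)v_n$, and of a remainder $\preceq|U_{n+1}-U_n|_d^2$. Thus
\begin{equation}\label{rec}
e_{n+1}\preceq\theta_n^{-s/4}+\theta_n^{3d-s/4}e_n+\theta_n^{6d}e_n^2 .
\end{equation}
The right-hand side is at most $3\theta_n^{-2}\theta_{n+1}^{-a}$. The hidden factors in \eqref{step} and \eqref{rec} do not depend on $n$, $N_1$ or $N$. We choose $N_1>r+2$ so large that, for $j\le s+2d$, they are at most $\theta_0$. This proves the induction step. We then choose $N$ so large that $e_0\le\theta_0^{-a}$. So $U_n$ converges in $C^d$ to a solution $U$ with $|U-U^a|_r\le\eps^r$.

For smoothness, fix $\eps$ and take any larger $s$. By \eqref{step}, condition \eqref{state} holds for this $s$ when $n$ is large. Then \eqref{rec} holds too, with a factor at most $\theta_n/3$. If $b\ge a$ and $s\ge6b+10$, it shows that $e_n\le\theta_n^{-b}$ implies $e_{n+1}\le\theta_{n+1}^{-b-1}$. Hence $e_n$ decays faster than every power of $\theta_n$. By \eqref{step}, $U_n$ converges in every $C^j$.
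\end{proof}

\subsection{Model error bounds}
We can now prove the main result. Recall that $\delta=\eps$ in regime (E) and $\delta=\eps^{1/2}$ in regime (I).

\begin{theorem}\label{main}
Let $(x,\lambda)$ be a solution of the surface problem \eqref{S} that satisfies Assumption~\ref{ass}.
\begin{enumerate}
\item[(i)] For all sufficiently small $\eps$, the film problem \eqref{F} has a smooth solution $(X,p)$ on $\overline\Omega\times[0,t_*]$. Each $X(\cdot,t)$ is an embedding, and for every $r$
\begin{equation}\label{bound}
|X-x|_r+|\eps^{-1}\partial_zX-g\bn|_r+|T-T^0|_r+|\lambda_\pm-\lambda|_r\le C_r\,\delta .
\end{equation}
\item[(ii)] For every $r$ there are $N$ and $\eps_0>0$ with the following property. Let $\eps\le\eps_0$, and let $(\tilde X,\tilde p)$ be a smooth solution of \eqref{F} on some interval $[0,t_1]$, $0<t_1\le t_*$, with
\[
\|(\tilde X-X)(0)\|_{C^N(\overline\Omega)}+\|(\tilde X_t-X_t)(0)\|_{C^N(\overline\Omega)}\le\eps^N .
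\]
Then it extends to a smooth solution on $[0,t_*]$, which also satisfies \eqref{bound}.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $\vartheta$ be smooth, equal to $1$ near $-1$ and to $0$ on $[0,\infty)$. We apply Lemma~\ref{lemNM} with $t_0=-\eps$, $U^0=U^a$ and $\Xi=\vartheta(t/\eps)\Phi(U^a)=\mathcal O(\eps^\infty)$. The resulting $U$ solves \eqref{F} for $t\ge0$. Letting $r\to\infty$ slowly as $\eps\to0$, we obtain a family with $U-U^a=\mathcal O(\eps^\infty)$. Now \eqref{bound} follows from \eqref{close}.

Regard $X(\cdot,t)$ as a map on the tube $\{x+\eps zg\bn\}$. Its derivative is $\mathbf I+\mathcal O(\delta)$. Inner and Euclidean distances in the tube are uniformly equivalent, so this map is injective.

(ii) The pressure of a solution is determined by $(X,X_t)$ through a Dirichlet problem. Indeed, its Eulerian Laplacian is $\tr\nabla f-\tr L^2$, and its boundary values are given by the normal component of the boundary condition. The same holds for $U^a$ up to $\mathcal O(\eps^\infty)$. On the fixed domain $\Omega$, the $H^s$ estimates for this problem have constants $\preceq1$. The momentum equation then gives $X_{tt}$.

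We differentiate these relations repeatedly in time. Each step loses finitely many derivatives and a power of $\eps$. Given $N'$, we can therefore choose $N$ such that all derivatives of $\tilde U-U^a$ of order at most $2N'$ are bounded by $\eps^{N'+1}$ at $t=0$. Borel's construction yields a smooth $U^0$ on $[0,t_*]$ such that $U^0-\tilde U$ is flat at $0$ and $|U^0-U^a|_{N'}\le\eps^{N'}$. For large $N'$, Lemma~\ref{lemNM} with $t_0=0$ and $\Xi=0$ gives a smooth solution $\hat U$ on $[0,t_*]$ with $|\hat U-U^a|_{r+2d}\le\eps^2$. It satisfies \eqref{bound}.

It remains to show that $v=\tilde U-\hat U$ vanishes on $[0,t_1]$. Here $\eps$ is fixed, and norms are taken over $[0,t]$. The function $v$ is flat at $0$. Interpolation with $C^{8d}$ gives $|v|_{2d}\le C|v|_0^{3/4}$. As long as $|v|_0$ is small, Taylor's formula gives $|\Phi'(\hat U)v|_d\le C|v|_{2d}^2$. Lemma~\ref{lemtame}, with $s=0$ and $\theta=1$, then yields $|v|_0\le C|v|_0^{3/2}$, where $C$ is independent of $t$. Since $|v|_0$ is continuous in $t$ and vanishes for $t=0$, it vanishes identically.
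\end{proof}

\begin{remark}\rm
The norms in \eqref{bound} include time derivatives. So the bound covers the position and curvature of both faces, the velocity, the pressure and the stress. The film has thickness $2\eps(g+\mathcal O(\delta))$. The proof also shows that the solution in (i) has a complete asymptotic expansion in powers of $\delta$.
\end{remark}

\begin{remark}\rm
The theorem identifies where the terms in \eqref{SNS} come from. The bulk viscosity produces the operator $\Div_\Gamma E(\cdot)$, including its normal component. Incompressibility of the liquid alone leads to the extensible system. Inextensibility comes from the faces, whose elasticity acts as a penalty for the constraint $J=1$. The tension converges to the corresponding Lagrange multiplier. The error bound $\delta=1/k$ is the inverse penalty parameter, as for the inconsistent penalty formulation in \cite[Section 2]{JR}.
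\end{remark}

\begin{remark}\rm
For $\alpha=0$, the condition on $\sigma$ says that the second equation in \eqref{split} is hyperbolic. Viscous sheets under compression are known to buckle \cite{BNT,Ho}. We therefore expect (ii) to fail if $\sigma$ has a negative eigenvalue, but we do not prove this. We also do not treat initial data that generate an initial layer, and we have not tried to optimize $N$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ALP} H. Abels, Y. Liu, and A. Poiatti, \emph{Local well-posedness of a model for fluidic elastic membranes}, arXiv:2612.15800.
\bibitem{AD} M. Arroyo and A. DeSimone, \emph{Relaxation dynamics of fluid membranes}, Phys. Rev. E, 79 (2009).
\bibitem{BRS} P. Brandner, A. Reusken, and P. Schwering, \emph{On derivations of evolving surface Navier-Stokes equations}, Interfaces Free Bound., 24 (2022).
\bibitem{BN} D. Bresch and P. Noble, \emph{Mathematical justification of a shallow water model}, Methods Appl. Anal., 14 (2007).
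\bibitem{BNT} J. D. Buckmaster, A. Nachman, and L. Ting, \emph{The buckling and stretching of a viscida}, J. Fluid Mech., 69 (1975).
\bibitem{Ch} J.-M. Chomaz, \emph{The dynamics of a viscous soap film with soluble surfactant}, J. Fluid Mech., 442 (2001).
\bibitem{EM} C. M. Elliott and A. Mavrakis, \emph{A fully discrete surface finite element method for the Navier-Stokes equations on evolving surfaces with prescribed normal velocity}, arXiv:2512.11737.
\bibitem{FHO} B. W. van de Fliert, P. D. Howell, and J. R. Ockendon, \emph{Pressure-driven flow of a thin viscous sheet}, J. Fluid Mech., 292 (1995).
\bibitem{GN} H. Garcke and R. N\"urnberg, \emph{A parametric finite element method for the incompressible Navier-Stokes equations on an evolving surface}, arXiv:2508.19198.
\bibitem{GP} M. G\"unther and G. Prokert, \emph{A justification for the thin film approximation of Stokes flow with surface tension}, J. Differential Equations, 245 (2008).
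\bibitem{Ho} P. D. Howell, \emph{Models for thin viscous sheets}, European J. Appl. Math., 7 (1996).
\bibitem{JOR} T. Jankuhn, M. A. Olshanskii, and A. Reusken, \emph{Incompressible fluid problems on embedded surfaces: Modeling and variational formulations}, Interfaces Free Bound., 20 (2018).
\bibitem{JORZ} T. Jankuhn, M. A. Olshanskii, A. Reusken, and A. Zhiliakov, \emph{Error analysis of higher order trace finite element methods for the surface Stokes equations}, arXiv:2003.06972.
\bibitem{JR} T. Jankuhn and A. Reusken, \emph{Trace finite element methods for surface vector-Laplace equations}, arXiv:1904.12494.
\bibitem{KLG} H. Koba, C. Liu, and Y. Giga, \emph{Energetic variational approaches for incompressible fluid systems on an evolving surface}, Quart. Appl. Math., 75 (2017).
\bibitem{KV} R. V. Kohn and M. Vogelius, \emph{A new model for thin plates with rapidly varying thickness. II: A convergence proof}, Quart. Appl. Math., 43 (1985).
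\bibitem{Li} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math., 162 (2005).
\bibitem{Mi18} T.-H. Miura, \emph{On singular limit equations for incompressible fluids in moving thin domains}, Quart. Appl. Math., 76 (2018).
\bibitem{Mi20} T.-H. Miura, \emph{Navier-Stokes equations in a curved thin domain, Part III: thin-film limit}, Adv. Differential Equations, 25 (2020).
\bibitem{Mo} J. Moser, \emph{A new technique for the construction of solutions of nonlinear differential equations}, Proc. Natl. Acad. Sci. USA, 47 (1961).
\bibitem{NRV} I. Nitschke, S. Reuther, and A. Voigt, \emph{Hydrodynamic interactions in polar liquid crystals on evolving surfaces}, Phys. Rev. Fluids, 4 (2019).
\bibitem{ORS} M. A. Olshanskii, A. Reusken, and P. Schwering, \emph{An Eulerian finite element method for tangential Navier-Stokes equations on evolving surfaces}, arXiv:2302.00779.
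\bibitem{SV} J. M. Sischka and A. Voigt, \emph{Fluid deformable surfaces with variable thickness -- a Surface Shallow-Water-Helfrich model}, arXiv:2610.11903.
\bibitem{TZ} R. Temam and M. Ziane, \emph{Navier-Stokes equations in thin spherical domains}, Contemp. Math., 209 (1997).
\bibitem{TeZ} B. Texier and K. Zumbrun, \emph{Nash-Moser iteration and singular perturbations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 28 (2011).
\bibitem{WZZ} W. Wang, P. Zhang, and Z. Zhang, \emph{Well-posedness of hydrodynamics on the moving elastic surface}, Arch. Ration. Mech. Anal., 206 (2012).
\end{thebibliography}
\end{document}
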